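\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{indentfirst,amsmath,amsthm,amssymb,a4wide}

\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\X{{\mathcal X}}
\def\Z{{\mathcal Z}}
\def\F{{\mathcal F}}
\def\Pol{{\mathcal P}}
\def\wt{{\rm wt}\,}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title{Finiteness of unitary holomorphic vertex operator algebras with a given character}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
It is shown that, up to isomorphism, only finitely many unitary holomorphic vertex operator algebras can have the same character. In particular, there are finitely many with central charge $c\leq 40$, finitely many with the character of the moonshine module, and countably many altogether. The same holds for the associated conformal nets. The main step is a local equivalence of neighbouring theories: in an algebraic family the Hilbert spaces can be identified so that, to first order, the variation of a field is localized arbitrarily close to the field itself. This forces the family to be constant.
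\end{abstract}

\section{Introduction}

A chiral conformal field theory of central charge $c$ is a local extension of the theory generated by its stress-energy field. As a representation of the latter, it is a direct sum of highest weight representations $U_{c,h}$. Weiner \cite{weiner} completed the description of these building blocks. Restricted to the diffeomorphisms localized in an interval, they are all equivalent for a given $c$, and they are inequivalent for different values of $c$. Thus the local algebras see the parameter $c$ but not the parameter $h$.

A principal reason for studying these sectors is the classification of the extensions themselves. For $c<1$ there is a finite list of them at each central charge \cite{KL}. For large $c$ one cannot hope for a list, and two more basic questions take its place. Can the local structure of a rational theory depend on a continuous parameter once $c$ is fixed? Is the number of theories finite?

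It is convenient to ask this for unitary vertex operator algebras (VOAs). Every conformal net comes from one \cite{HT1,HT2}, and every strongly rational one generates a completely rational net \cite{CKLW,OAI}. The central case is that of {\it holomorphic} VOAs, whose only irreducible module is the vacuum. They are the analogues of even unimodular lattices, and their central charge is a multiple of $8$.

For $c=8$ and $c=16$ they all come from lattices \cite{DM1}. For $c=24$ there are $70$ with $V_1\neq 0$; see \cite{Sch,ELMS} and the references there. The conjecture of Frenkel, Lepowsky and Meurman \cite{FLM} that there is only one with $V_1=0$ is open. For $c=32$ the lattices alone give more than $10^9$ examples \cite{King}. H\"ohn \cite{Hoehn} conjectured that every genus of VOAs is finite, and in particular that there are finitely many holomorphic VOAs of each central charge. The related conjecture that strongly rational VOAs have no deformations has been verified for affine VOAs \cite{LQ}. Higher genus partition functions have been studied as invariants in \cite{CC}. To our knowledge, however, even a continuum of unitary theories with $c=24$ and $V_1=0$ had not been excluded.

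In this paper it is shown that {\it only finitely many unitary holomorphic VOAs have a given character} (Theorem \ref{main}). This proves the unitary holomorphic case of H\"ohn's conjecture for $c\leq 40$. For general $c$ it reduces that case to a bound on the numbers $\dim V_n$, $n\leq c/24$. We do not prove such a bound. Nor do we treat non-unitary or non-holomorphic VOAs, and the proof gives no estimate for the number of theories.

The proof has three ingredients. The first is the twist field of the flip of $V\otimes V$, which for holomorphic $V$ is invertible in an algebraic sense. It bounds the weights of the generators of $V$, so that the theories with a given character lie in a finite dimensional variety. The second is analytic continuation in the parameter, a method also used in \cite{weiner}. Here it shows that the derivatives of the fields along the variety obey polynomial energy bounds. The third is local equivalence: with the twist field one can cut the circle into short intervals and compare neighbouring theories on each of them. A short distance expansion then shows that the derivative of the structure constants is a mere change of basis.

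Several of the tools have precedents. Twisted sectors of permutations were used to detect rationality in \cite{LX}, and were related to $C_2$-algebras in \cite{GG}; they also play a role in \cite{OAI}. The cutting procedure combines Kato's parallel transport \cite{Kato} with conditional expectations, in the spirit of the decomposition of derivations of spin systems into local terms \cite{KS}. Expansions of localized operators in pointlike fields go back, in the chiral setting, to \cite{FJ}.

\section{Preliminaries}

All VOAs are of CFT type: $V=\oplus_{n\geq 0}V_n$ with $V_0=\CC\Omega$ and $\dim V_n<\infty$. The conformal vector is denoted by $\nu$. For $a\in V_d$ we write $\wt a=d$ and
$$
Y(a,z)=\sum_j a_{(j)}z^{-j-1}=\sum_k a_k z^{-k-d}.
$$
A simple VOA is {\it unitary} if it is the complexification of a real VOA whose invariant bilinear form, normalized by $(\Omega,\Omega)=1$, is positive definite. The scalar product $\langle\cdot,\cdot\rangle$ is the sesquilinear extension of this form, linear in the second variable. See \cite{CKLW} for background.

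A VOA is {\it strongly rational} if it is simple, self-dual, rational and $C_2$-cofinite. It is {\it holomorphic} if in addition it is its own only irreducible module. In this case, by Zhu's theorem \cite{Zhu}, $c$ is a multiple of $8$ and the character $q^{-c/24}\sum_n (\dim V_n)q^n$ is a linear combination of the functions $j^{c/24-i}$, $0\leq i\leq c/24$. Hence the character is determined by $c$ and by the numbers $\dim V_n$, $n\leq c/24$.

Let $F_k$ be operators such that $F_k$ lowers the energy by $k$. We call them {\it polynomially bounded} if the norm of $F_k$ on the energy level $n$ is at most a polynomial in $n+|k|$. We shall use the following result \cite[Theorem 1.1 and Section 3]{OAI}. If $V$ is unitary and strongly rational, then the modes of each $a\in V$ are polynomially bounded on every unitary module with finite dimensional energy levels. Moreover, the closures of the smeared fields
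$$
a(f)=\oint_{S^1} f(z)Y(a,z)\frac{dz}{2\pi i}\qquad (f\in C^\infty(S^1))
$$
generate a conformal net on the completion of $V$.

A {\it smooth operator} is a linear map of the space $\cap_m{\mathcal D}(L_0^m)$ of smooth vectors into itself which has an adjoint of the same kind. Such maps are automatically continuous, and they form a $*$-algebra. Smearing a polynomially bounded family gives a smooth operator. If $R$ is a smooth operator for $V$, then $R^{(1)}=R\otimes 1$ and $R^{(2)}=1\otimes R$ are smooth operators for $V\otimes V$.

A smooth operator for $V$ is called {\it trivial} on an open set $O\subset S^1$ if it commutes with all $a(f)$ with ${\rm supp}\,f\subset O$. For $V\otimes V$ we require commutation with $a(f)^{(1)}$ and $a(f)^{(2)}$. By partitions of unity, triviality is a local property of $O$.

\begin{lemma}\label{duality}
Let $V$ be unitary and strongly rational, and let $I,I'$ be complementary open intervals. Let $R$ and $Q$ be smooth operators for $V\otimes V$, trivial on $I$ and on $I'$, respectively. Then $RQ=QR$.
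\end{lemma}
\begin{proof}
Let $\Pol(I)$ be the $*$-algebra generated by the $a(f)^{(i)}$ with ${\rm supp}\,f\subset I$. Let $S_I$ be the Tomita operator of the local algebra of $I$ in the tensor square of the net. By the Bisognano-Wichmann property and Haag duality \cite{FrG}, the modular group acts by dilations and $S_{I'}=S_I^*$. The vectors $a(f)\Omega\otimes b(g)\Omega$, with $f,g$ supported in $I$, span a dense and dilation invariant subspace of the domain of $S_I$. Hence they span a core.

As $R$ commutes with $\Pol(I)$, we have $\langle R^*\Omega,P\Omega\rangle=\langle P^*\Omega,R\Omega\rangle$ for $P\in\Pol(I)$. By the core property, $S_I^*R\Omega=R^*\Omega$. In the same way $S_IQ\Omega=Q^*\Omega$. Therefore $\langle\Omega,RQ\Omega\rangle=\langle\Omega,QR\Omega\rangle$. We may replace $Q$ by $PQ$ and $R$ by $RP'$, where $P\in\Pol(I)$ and $P'\in\Pol(I')$. This gives $\langle P^*\Omega,[Q,R]P'\Omega\rangle=0$. Since $\Pol(I)\Omega$ and $\Pol(I')\Omega$ are dense and $[Q,R]$ has an adjoint, the claim follows.
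\end{proof}

\section{Generation of the theory using the twist field}

From now on, until the proof of the last theorem, $c$ is a positive multiple of $16$ and $h=c/16$. In this section $V$ is a unitary holomorphic VOA of central charge $c$.

Let $A=V\otimes V$, and let $A^\pm$ be the eigenspaces of the flip. By \cite{BDM}, the space $V$ carries a flip-twisted $A$-module $T$ with
$$
Y_T(a\otimes\Omega,z)=Y(\Delta(z)a,z^{1/2}),\qquad
\Delta(z)=\exp\Big(\sum_{j>0}\alpha_jz^{-j/2}L_j\Big)\,(2z^{1/2})^{-L_0},
$$
where the $\alpha_j$ are universal real constants. Its Virasoro operators are $L^T_k=\frac12L_{2k}+h\delta_{k,0}$, so $V_n\subset T$ has energy $h+n/2$. This module is unitary for the scalar product of $V$. Let $T^+$ and $T^-$ be the sums of the $V_n$ with $n$ even and odd, respectively.

Whenever half-integer powers of $z$ occur, we smear with test functions supported in a fixed proper open arc $J$, on which a branch of $z^{1/2}$ has been chosen.

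\begin{proposition}\label{twist}
There is a field $\sigma(z)=\sum_{k\in\frac12\ZZ}\sigma_kz^{-k-h}$ on $A\oplus T$, exchanging $A$ and $T$, with the following properties.
\begin{itemize}
\item[i)] The $\sigma_k$ are polynomially bounded and $\sigma_k^*=\sigma_{-k}$.
\item[ii)] For $a\in V_{n_1}$ and $b\in V_{n_2}$, the $V_n$-component of $\sigma(1)(a\otimes b)$ is a linear combination of vectors $L_{-2}^pL_{-1}^q(Pa)_{(j)}P'b$, where $P,P'$ are products of operators $L_i$, $i>0$. The coefficients depend only on $c,n,n_1,n_2$.
\item[iii)] There are real numbers $\gamma_k$, depending only on $c$, with $\sum_{|k|\leq h}\gamma_k\sigma_k\sigma_k^*=1$.
\item[iv)] $\sigma(f)$ and $\sigma(g)$ commute if $f$ and $g$ have disjoint supports. Each open subinterval of $J$ contains the supports of finitely many functions $f_\alpha,f'_\alpha$, independent of $V$, such that
\begin{equation}\label{unity}
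\sum_\alpha\sigma(f'_\alpha)\sigma(f_\alpha)=1\quad\mbox{on }A\oplus T.
\end{equation}
\item[v)] Let $W$ be the restriction of $\sigma(f)\sigma(g)$ to $A$. If $\varphi$ is supported outside a subinterval of $J$ containing the supports of $f$ and $g$, then $W$ commutes with $a(\varphi)^{(1)}$ and $a(\varphi)^{(2)}$. If the support of $\varphi$ lies between those of $f$ and $g$, then
$$
Wa(\varphi)^{(1)}=a(\varphi)^{(2)}W,\qquad Wa(\varphi)^{(2)}=a(\varphi)^{(1)}W.
$$
\end{itemize}
\end{proposition}
\begin{proof}
The VOA $A^+$ is strongly rational \cite{CM}, and the lowest energy $h$ of $T$ is a positive integer. By the theory of cyclic orbifolds \cite[Section 5]{EMS}, the modules $A^\pm,T^\pm$ are simple currents of $A^+$, the sum $A^+\oplus T^+$ is a simple VOA, and $A^-\oplus T^-$ is a $\ZZ_2$-twisted module for it. This is where we use that $V$ is holomorphic.

Choose a lowest energy vector $\tau\in T^+$ with $\tau_{(2h-1)}\tau=\Omega$, and let $\sigma$ be its field. It has integer modes on $A^+\oplus T^+$ and modes in $\ZZ+\frac12$ on $A^-\oplus T^-$. On either part
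\begin{equation}\label{comm}
[\sigma_k,\sigma_l]=\sum_{j=0}^{2h-1}\binom{k+h-1}{j}(\tau_{(j)}\tau)_{k+l}.
\end{equation}
Spaces of intertwining operators between simple currents have dimension at most one. So we may normalize the identification of $T^\pm$ with subspaces of $V$ in such a way that $\sigma$ acts on $A$ as
$$
\kappa(z)v=e^{zL^T_{-1}}Y_T(v,e^{i\pi}z)\Omega .
$$
The adjoint of $\kappa$ is again an intertwining operator, so $\sigma_k=\lambda_\pm(\kappa_{-k})^*$ on $T^\pm$ for some constants $\lambda_\pm$. For $v\in A^\pm$ and large $k$ we have $\lambda_\pm\|\kappa_{-k}v\|^2=\langle v,[\sigma_k,\sigma_{-k}]v\rangle$. By (\ref{comm}) this gives $\lambda_\pm>0$, and the choice $v=\Omega\otimes\Omega$ gives $\lambda_+=1$.

The fields $\tau_{(j)}\tau\in A^+$ are polynomially bounded on the unitary modules $A^\pm,T^\pm$. For the moment, rescale the scalar product of $T^-$ so that $\sigma_k^*=\sigma_{-k}$. For $k>0$,
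$$
\|\sigma_{-k}v\|^2=\|\sigma_kv\|^2+\langle v,[\sigma_k,\sigma_{-k}]v\rangle .
$$
So the squared norm of $\sigma_{-k}$ on level $n$ exceeds that on level $n-k$ by at most a polynomial. Descending in $n$, as in \cite{CTW}, we get polynomial bounds for $k\neq0$. The case $k=0$ follows from $h\sigma_0=[L_1,\sigma_{-1}]$.

In smeared form (\ref{comm}) reads $[\sigma(f),\sigma(g)]=\sum_j\frac1{j!}(\tau_{(j)}\tau)(f^{(j)}g)$, which vanishes for disjoint supports. Take $\chi$ with small support and $\oint\chi^2\frac{dz}{2\pi i}=1$. Smearing the commutator with $\chi(z)\chi(w)(z-w)^{2h-1}$ leaves only the term $j=2h-1$, and yields (\ref{unity}). This proves iv).

Let $u\in A^\pm$. The matrix elements of $Y_T(u,w)\kappa(z)$ and $\kappa(z)Y(u,w)$ are the expansions of one function of $w$, in $|w|>|z|$ and $|w|<|z|$ respectively. For $u\in A^+$ it is a rational function with poles only at $0,z,\infty$. For $u\in A^-$ it is $(w-z)^{1/2}$ times such a function. Taking boundary values, $\kappa(f)$ intertwines the fields of $A^+$ supported away from $f$. It intertwines those of $A^-$ up to a sign, and the sign is opposite on the two sides of the support of $f$. Together with the adjoint relations, this gives v) for the operators $\kappa(f)^*\kappa(g)$. In particular, by (\ref{unity}), the operator equal to $\lambda_\pm^{-1}$ on $A^\pm$ commutes with nonzero smeared fields of $A^-$. Hence $\lambda_-=\lambda_+=1$, and i) and v) follow.

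By (\ref{comm}), $[\sigma_k,\sigma_{-k}]$ is a polynomial in $k$ with leading term $k^{2h-1}/(2h-1)!$. Its finite difference of order $2h-1$ is therefore the identity. Using $2h$ consecutive values of $k$ in $[-h,h]$, integer or half-integer, we obtain iii). Finally, ii) follows from $L^T_{-1}=\frac12L_{-2}$ and
$$
Y_T(a\otimes b,z)\Omega=e^{-z^{1/2}L_{-1}}\,Y(\Delta(z)a,2z^{1/2})\,\Delta(e^{2\pi i}z)b. \qedhere
$$
\end{proof}

For $|k|\leq h$ the operator $\sigma_k^*$ maps $V_n\subset T$ to energies at most $n/2+2h$ in $A$. So iii) says that $V_n$ is spanned by the components of the vectors $\sigma(1)(a\otimes b)$ with
\begin{equation}\label{halving}
\wt a+\wt b\leq n/2+c/8 .
\end{equation}

\begin{corollary}\label{generation}
$V$ is strongly generated by its vectors of weight at most $c/4$.
\end{corollary}
\begin{proof}
Let $n>c/4$. Then (\ref{halving}) gives $\wt a+\wt b<n$. Each vector listed in ii) has the form $u_{(j)}v$, with $j<0$ and with $u,v$ of weight less than $n$. This is equivalent to the claim \cite{KaLi}.
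\end{proof}

\section{Dependence of the fields on the structure constants}

We now fix a character with $d_n=\dim V_n$, and put $N=c$. The letter $K$ denotes constants which may change from line to line, but do not depend on the energy.

Let $V$ be a unitary holomorphic VOA with this character. Choose an orthonormal basis $(e_i)$ of $V_1\oplus\ldots\oplus V_N$ consisting of real homogeneous vectors, with $e_1=\sqrt{2/c}\,\nu$. A {\it word} is an expression $e_{i_1(m_1)}\cdots e_{i_l(m_l)}\Omega$, and its {\it length} is $\sum_j\wt e_{i_j}$. It is a {\it monomial} if all $m_j$ are negative; then its length is at most its weight. By Corollary \ref{generation} we can choose real numbers $x^\mu_{ijk}$ such that
\begin{equation}\label{ope}
e_{i(k)}e_j=\sum_\mu x^\mu_{ijk}\,\mu\qquad(k\geq0),
\end{equation}
where $\mu$ runs over the monomials of the appropriate weight. These finitely many numbers form a point $x\in\RR^D$. Let $\X\subset\RR^D$ be the set of points obtained from all such $V$ and all choices.

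\begin{lemma}\label{words}
A word of length $\ell$ is a combination of monomials whose coefficients are universal polynomials in $x$ of degree at most $\ell$. The invariant form of two words of lengths $\ell,\ell'$ is a universal polynomial in $x$ of degree at most $K(\ell+\ell')$.
\end{lemma}
\begin{proof}
By the Borcherds identity, a mode of one word applied to another word is a finite numerical combination of words whose length is the sum of the two lengths. Now move the nonnegative modes of a word to the right. By (\ref{ope}), each commutator replaces two letters $e_i,e_j$ by a mode of a monomial of length less than $\wt e_i+\wt e_j$, at the cost of one factor $x^\mu_{ijk}$. The first claim follows by induction on the length.

The adjoint of a mode of $e_i$ is a combination of modes of the vectors $L_1^je_i$, $j\leq N$. These are multiples of words of length at most $3N$. So the second claim reduces to the first for words of weight zero.
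\end{proof}

The proof applies to every simple self-dual VOA with a homogeneous basis $(e_i)$ of $V_1\oplus\ldots\oplus V_N$ which generates it, satisfies (\ref{ope}), and has $e_1=\sqrt{2/c}\,\nu$. Since the invariant form is nondegenerate, $x$ determines such a VOA up to isomorphism. We denote it by $V^x$.

For the rest of this section, $\Z\subset\RR^D$ is an irreducible real algebraic set in which $\X\cap\Z$ is Zariski dense.

\begin{lemma}\label{open}
$\X$ contains a nonempty open subset $O$ of the nonsingular locus of $\Z$.
\end{lemma}
\begin{proof}
Regard $R=\RR[\Z]$ as a ring of functions on $\X\cap\Z$. The $R$-span of the words in $\prod_{x\in\X\cap\Z}V^x$ is a vertex algebra over $R$. It is spanned by the monomials, its weight zero part is $R\Omega$, and it has an $R$-valued invariant form. Specialize it at any $x\in\Z$, complexify, and divide by the radical of the form. The result is a simple self-dual VOA $V^x$, strongly generated by the orthonormal vectors $e_i$ and satisfying (\ref{ope}). We have $\dim V^x_n\leq d_n$, since this is a polynomial condition on the Gram matrix of the monomials.

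Let $x_0\in\X$ be a nonsingular point of $\Z$. For each $n$, a basis of monomials of $V_n^{x_0}$ remains a basis of $V_n^x$ for $x$ near $x_0$. The structure constants in such bases are continuous in $x$.

Choose $n_0$ such that $V_n^{x_0}\subset C_2(V^{x_0})$ for $n>n_0$. For $x$ near $x_0$ the same inclusion holds for $n_0<n\leq n_0+N$. It then holds for all $n>n_0$, because the algebra $V^x/C_2(V^x)$ is generated in degrees at most $N$. So $V^x$ is $C_2$-cofinite, and its Zhu algebra is spanned by the vectors of weight at most $n_0$.

The Zhu algebra of $V^{x_0}$ is $\CC$. Hence, for some $n_1\geq n_0$, the space $\oplus_{n\leq n_1}V_n^{x_0}$ is spanned by $\Omega$ and finitely many of Zhu's elements $a\circ b$. This too is an open condition, so the Zhu algebra of $V^x$ is $\CC$. A simple self-dual $C_2$-cofinite VOA with semisimple Zhu algebra is rational \cite{McR}. Thus $V^x$ is holomorphic for all $x$ in a connected neighbourhood $O$ of $x_0$, on which we may also assume that $\dim V^x_n=d_n$ for $n\leq N$.

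It follows that all these $V^x$ have the same character. So at every level the Gram matrix of the monomials has constant rank on $O$. Being positive semidefinite at $x_0$, it is so on all of $O$. Hence $V^x$ is unitary and $x\in\X$.
\end{proof}

By Proposition \ref{twist} ii), the matrix elements of $\sigma_k$ between words are polynomials in $x$. The set of $x\in O$ for which $\sigma$ and the $e_i$ obey polynomial bounds with prescribed constants is therefore closed. By Baire's theorem we may shrink $O$ so that these bounds are uniform on $O$. The bounds for the modes of any fixed word are then uniform as well, by the estimate for normally ordered products in \cite[Proposition 6.1]{CKLW}.

We need such bounds for derivatives in $x$, too. This requires a careful identification of the spaces $V^x$.

\begin{proposition}\label{tame}
Let $t\mapsto x(t)$ be a real analytic periodic curve in $O$. There are grading preserving unitaries $V^{x(0)}\to V^{x(t)}$, preserving $\Omega$, with the following property. When transported to $t=0$, the modes $\sigma_k$ and the modes $a_k$ of each word $a$ are smooth in $t$, and they and their first derivatives are polynomially bounded, uniformly in $t$.
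\end{proposition}
\begin{proof}
{\it Spanning sets.} We construct finite dimensional Hilbert spaces $\F_n$ and self-adjoint operators $\Gamma_n$ on them, both independent of $x$, and maps $\pi_n:\F_n\to V_n^x$ such that
\begin{equation}\label{frame}
\pi_n\Gamma_n\pi_n^*=1 .
\end{equation}
For $n\leq N$ let $\pi_n$ be given by the chosen orthonormal basis, and let $\Gamma_n=1$. For $n>N$ let $\F_n$ be the sum of the spaces $\F_{n_1}\otimes\F_{n_2}$ over the pairs with $k:=n_1+n_2-h-n/2\in[-h,h]$. On such a summand put
$$
\pi_n=\sigma_k\circ(\pi_{n_1}\otimes\pi_{n_2}),\qquad\Gamma_n=\gamma_k\,\Gamma_{n_1}\otimes\Gamma_{n_2}.
$$
Then (\ref{frame}) follows by induction from Proposition \ref{twist} iii). Here $n_1+n_2\leq5n/8$ by (\ref{halving}). So induction also gives $\|\pi_n\|,\|\Gamma_n\|\leq K^n$, uniformly on $O$.

By Proposition \ref{twist} ii), one step of the recursion adds at most $2(n+n_1+n_2)\leq4n$ to the length of the words involved. Hence $\pi_n$ maps each vector of $\F_n$ to a fixed numerical combination of words of length at most $11n$.

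Let $Q$ be the block from level $n$ to level $n'$ of the identity or of $a_k$, and put $m=n+n'+1$. By Lemma \ref{words}, $\pi_{n'}^*Q\pi_n$ is a matrix polynomial in $x$ of degree at most $Km$, and it is bounded by $K^m$ on $O$. The same holds for the blocks of $\sigma_k$, with $\pi_{n_1}\otimes\pi_{n_2}$ in place of $\pi_n$; everything below applies to them in the same way.

The complexification $\Z_\CC$ is irreducible, and $O$ is not pluripolar in it. So by Sadullaev's theorem \cite{Sad}, every compact $E\subset\Z_\CC$ admits a constant $K$ such that $\sup_E|p|\leq K^{\deg p}\sup_O|p|$ for all polynomials $p$. Consequently, as a function of $t$, the matrix $\pi_{n'}^*Q\pi_n$ is holomorphic and bounded by $K^m$ on a strip $|{\rm Im}\,t|\leq\rho$, with $\rho$ independent of $n$ and $n'$.

{\it Almost orthonormal frames.} Let $G=\pi_n^*\pi_n$, and choose $\eta=K^{-n}$ so small that $\eta\|\pi_n\Gamma_n\|^2\leq1$ on $O$. By the factorization theorem for positive definite matrix functions on the circle \cite{WM}, we have $G(t)+\eta=B(t)^*B(t)$ for real $t$. Here $B$ and $B^{-1}$ are periodic, bounded and holomorphic in the upper half plane. By the maximum principle both are bounded there by $K^{n+1}$. The formula
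$$
B(t)=\big(B(\bar t)^*\big)^{-1}(G(t)+\eta)
$$
continues $B$ to the whole strip, with a bound of the same form. For real $t$ put $s_n=\pi_n\Gamma_nB^*$. By (\ref{frame}),
$$
s_ns_n^*=1+\eta\,\pi_n\Gamma_n^2\pi_n^*,\qquad\mbox{so}\qquad1\leq s_ns_n^*\leq2 .
$$
The matrix $s_{n'}^*Qs_n$ extends holomorphically to the strip, where it is bounded by $K^m$. On the real line it is bounded by a polynomial $p(m)\geq1$. By the three lines theorem it is bounded by $Kp(m)$ for $|{\rm Im}\,t|\leq\rho/m$. By Cauchy's estimate, its derivative on the real line is at most $Kmp(m)/\rho$.

{\it Unitary frames.} In particular $s_n^*s_n$ has a polynomially bounded derivative, and its spectrum lies in $\{0\}\cup[1,2]$. The coisometry $u_n=(s_ns_n^*)^{-1/2}s_n$ equals $s_n\phi(s_n^*s_n)$, where $\phi(\lambda)=\lambda^{-1/2}$ near $[1,2]$ and $\phi=0$ near $0$. By the holomorphic functional calculus, the matrices $u_{n'}^*Qu_n$ have polynomially bounded derivatives. So does the projection $P=u_n^*u_n$.

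Let $w$ solve Kato's equation $\dot w=[\dot P,P]w$ with $w(0)=1$. Then $w$ is unitary and $wP(0)w^*=P$. The unitaries $u_n(t)w(t)u_n(0)^*$ have the required property. For $n=0$ we simply identify the vacuum vectors.
\end{proof}

\section{Local equivalence of neighbouring theories}

In this section and the next we fix a curve as in Proposition \ref{tame}, and write $V=V^{x(0)}$. We transport all operators to $V$, $A$ and $T$, and denote the derivative at $t=0$ by a dot. Operators without a dot are taken at $t=0$. By the proposition, derivatives of smeared fields are smooth operators. By dominated convergence, products can be differentiated by the Leibniz rule.

The identification of the spaces can be changed, to first order, by any smooth operator $X$ for $V$. Accordingly we set
$$
\partial_XR=\dot R+[X,R]\quad\mbox{on }V,\qquad
\partial_XR=\dot R+[X^{(1)}+X^{(2)},R]\quad\mbox{on }A.
$$
These operations also obey the Leibniz rule.

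Define a closed set $\Sigma_X\subset S^1\times S^1$ as follows. A pair $(p,q)$ is not in $\Sigma_X$ if $[\partial_Xa(f),b(g)]=0$ for all words $a,b$ and all $f,g$ supported in certain neighbourhoods of $p$ and $q$. Differentiating the locality relation, we get $[\partial_Xa(f),b(g)]=[\partial_Xb(g),a(f)]$ for disjoint supports. So $\Sigma_X$ is symmetric. Our aim is to confine it to a neighbourhood of the diagonal.

\begin{lemma}\label{cut}
Let $S^1$ be the disjoint union of two nondegenerate closed arcs $E_1,E_2$ and the two open arcs $I_+,I_-$ between them. For every $X$ there is an $X'$ with the following property. If $(p,q)\in\Sigma_{X'}$ and $p\in I_\epsilon$, then either
\begin{itemize}
\item[a)] $q\in I_\epsilon$ and $(p,q)\in\Sigma_X$, or
\item[b)] $q\in E_i$ for some $i$, and $(p,q')\in\Sigma_X$ for some $q'\in E_i$.
\end{itemize}
\end{lemma}
\begin{proof}
Choose the arc $J$ to contain $E_1\cup I_+\cup E_2$. Take families $f_\alpha,f_\alpha'$ supported in $E_1$ and $g_\beta,g_\beta'$ supported in $E_2$, as in (\ref{unity}). On $A$ put
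$$
W_{\alpha\beta}=\sigma(f_\alpha)\sigma(g_\beta),\qquad
W'_{\alpha\beta}=\sigma(g'_\beta)\sigma(f'_\alpha).
$$
Then $\sum W'W=1$, where we suppress the indices. These operators exchange the two copies of the fields in $I_+$, and commute with the fields in $I_-$. Let $\iota v=v\otimes\Omega$. For a smooth operator $R$ for $V$ define
$$
\Pi_+(R)=\iota^*\Big(\sum W'R^{(2)}W\Big)\iota,\qquad
\Pi_-(R)=\iota^*\Big(\sum W'R^{(1)}W\Big)\iota,
$$
and set
$$
X'=X+\iota^*\Big(\sum W'\,\partial_XW\Big)\iota .
$$

Let $f$ be supported in $I_+$, and write $a$ for $a(f)$. Apply $\partial_X$ to $Wa^{(1)}=a^{(2)}W$, multiply on the left by $W'$, and sum. We get
$$
(\partial_Xa)^{(1)}+\Big[\sum W'\,\partial_XW,\;a^{(1)}\Big]=\sum W'(\partial_Xa)^{(2)}W .
$$
For $f$ supported in $I_-$ we start from $Wa^{(1)}=a^{(1)}W$ instead. Compressing by $\iota$, we find in both cases
\begin{equation}\label{kato}
\partial_{X'}a(f)=\Pi_\epsilon\big(\partial_Xa(f)\big)\qquad({\rm supp}\,f\subset I_\epsilon).
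\end{equation}

It remains to see where $\Pi_\epsilon(R)$ is trivial. By the exchange relations, it is trivial on $I_{-\epsilon}$. For the same reason it is trivial on every open subset of $I_\epsilon$ on which $R$ is trivial. We claim that if $R$ is trivial on an open interval $E\supset E_i$, then $\Pi_\epsilon(R)$ is trivial near every point of $E_i$.

As $\sigma(f_\alpha)$ and $\sigma(g_\beta)$ commute, and likewise for the primed functions, we may assume $i=1$. Shrink $E$ so that it lies in $J$ and its closure misses $E_2$. Let $\tilde f_\gamma,\tilde f'_\gamma$ be any other family as in (\ref{unity}), supported in $E$. By Proposition \ref{twist} v) and Lemma \ref{duality}, $R^{(j)}$ commutes with the operators $\sigma(f_\alpha)\sigma(\tilde f'_\gamma)$ on $A$. Using (\ref{unity}) on $T$ twice, we obtain
\begin{align*}
\sum_\alpha\sigma(f'_\alpha)R^{(j)}\sigma(f_\alpha)
&=\sum_{\alpha,\gamma}\sigma(f'_\alpha)R^{(j)}\sigma(f_\alpha)\sigma(\tilde f'_\gamma)\sigma(\tilde f_\gamma)\\
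&=\sum_{\alpha,\gamma}\sigma(f'_\alpha)\sigma(f_\alpha)\sigma(\tilde f'_\gamma)R^{(j)}\sigma(\tilde f_\gamma)
=\sum_\gamma\sigma(\tilde f'_\gamma)R^{(j)}\sigma(\tilde f_\gamma).
\end{align*}
So $\Pi_\epsilon(R)$ does not change if $E_1$ is replaced by any other closed arc in $E$. Given a point of $E_1$, choose this arc away from the point. Then the point lies in one of the new arcs $I_\pm$, and $R$ is trivial near it. By the two observations above, $\Pi_\epsilon(R)$ is trivial near it. This proves the claim.

Now let $p\in I_\epsilon$. If $\{p\}\times E_i$ misses $\Sigma_X$, then by compactness $\partial_Xa(f)$ is trivial on a fixed neighbourhood of $E_i$ for all $a$ and all $f$ supported near $p$. The lemma therefore follows from (\ref{kato}) and the properties of $\Pi_\epsilon$.
\end{proof}

\begin{proposition}\label{local}
For each $\delta>0$ there is a smooth operator $X$ commuting with $L_0$ such that $[\partial_Xa(f),b(g)]=0$ whenever the angular distance between the supports of $f$ and $g$ exceeds $\delta$.
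\end{proposition}
\begin{proof}
We may assume that $\delta$ is small. Choose disjoint closed arcs $E_0,\ldots,E_r$ in cyclic order, such that the arcs and the gaps between them are all shorter than $\delta/5$. Starting from $X=0$, apply Lemma \ref{cut} to the pairs $(E_0,E_k)$ for $k=1,\ldots,r$ in turn. We claim that after step $k$, no pair in $\Sigma_X$ has its two points in different components of $S^1\setminus(E_0\cup E_j)$, for any $1\leq j\leq k$.

Let $(p,q)$ belong to the new set, with $p,q\notin E_0$. If both points lie in $E_k$, there is nothing to prove. Otherwise, by symmetry, we may assume $p\notin E_k$, so that the lemma applies. In case a) the points are not separated by $E_k$, and by induction they are not separated by an earlier $E_j$. In case b) we have $q\in E_k$, and the old set contains a pair $(p,q')$ with $q'\in E_k$. Since $q$ and $q'$ lie on the same side of each earlier $E_j$, the claim follows by induction again.

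After step $r$, the two points of any pair in $\Sigma_X$ which avoids $E_0$ are at distance less than $3\delta/5$. Apply the lemma once more, to the arcs $E_r$ and $E_1$, with $E_0\subset I_+$. Let $(p,q)$ belong to the resulting set. If both points lie in $E_r\cup I_+\cup E_1$, their distance is less than $\delta$. Otherwise we may assume $p\in I_-$. Then a) or b) provides a pair in the previous set which avoids $E_0$, and the distance between $p$ and $q$ is less than $4\delta/5$.

Thus we have found an $X$ with the stated commutation property. The property is an affine condition on $X$. It is invariant under rotations, because $L_0$ does not depend on $t$. So we may average $X$ over the rotations.
\end{proof}

\section{Proof of finiteness}

For fixed homogeneous $u,u'\in V$, the skew-symmetry $Y(v,1)u=e^{L_{-1}}Y(u,-1)v$ and the energy bounds for $u$ give
\begin{equation}\label{skew}
|\langle u',Y(v,1)u\rangle|\leq C(1+m)^s\|v\|\qquad(v\in V_m),
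\end{equation}
with $C$ and $s$ independent of $m$ and $v$.

Call a family of operators $F_k$ on $V$ {\it expandable} if there are vectors $\phi_m\in V_m$ such that $F_k=\sum_m(\phi_m)_k$ for all $k$, with convergence in each matrix element. Put $F(1)=\sum_kF_k$. Then $\phi=\sum_m\phi_m\in\prod_mV_m$ is determined by
\begin{equation}\label{symbol}
F(1)\Omega=e^{L_{-1}}\phi .
\end{equation}
In particular, an expandable family that annihilates $\Omega$ is zero.

\begin{lemma}\label{expansion}
There is an absolute constant $K_0\geq5$ with the following property. Let $\delta<1/K_0$, let $X$ be as in Proposition \ref{local}, and let $a$ be a word. Then the family $F_k=\partial_Xa_k$ is expandable, with $\|\phi_m\|=O((K_0\delta)^m)$.
\end{lemma}
\begin{proof}
The family is polynomially bounded. Define $\phi$ by (\ref{symbol}). For homogeneous $v,u'\in V$ consider
$$
g(w)=\langle u',Y(v,w)F(1)\Omega\rangle\quad(|w|>1),\qquad
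g(w)=\langle u',F(1)Y(v,w)\Omega\rangle\quad(|w|<1).
$$
By Proposition \ref{local}, the two distributional boundary values agree outside the arc $|\arg w|\leq\delta$. So $g$ is holomorphic on the complement of this arc in $\CC$. Its expansion at infinity is
\begin{equation}\label{laurent}
g(w)=\sum_m\langle u',e^{L_{-1}}Y(v,w-1)\phi_m\rangle .
\end{equation}

First take $u'=\Omega$, and let $v$ be a quasi-primary unit vector of weight $n\geq1$. Then $\|v_{-k}\Omega\|^2=\|v_k^*\Omega\|^2=\binom{k+n-1}{2n-1}$ for $k\geq n$. Let $d=\big||w|-1\big|$, and suppose $0<d\leq\frac12$. We have
$$
\sum_k\binom{k+n-1}{2n-1}e^{-kd/2}\leq(4/d)^{2n}.
$$
By the Cauchy-Schwarz inequality, $|g(w)|\leq Cd^{-s}(8/d)^n$, with $C$ and $s$ independent of $v$ and $n$. Average the subharmonic function $\log|g|$ over discs of radius $\delta/2$ centred on the circle $|w-1|=2\delta$. This gives $|g|\leq C'(K_1/\delta)^n$ on that circle, with an absolute constant $K_1$.

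The coefficient of $(w-1)^{-n-m}$ in (\ref{laurent}) is $\langle v_m^*\Omega,\phi_m\rangle$. By Cauchy's estimate it is at most $C'(K_2\delta)^m$ for $m\geq n$, with an absolute constant $K_2$. The vectors $v_m^*\Omega$ have norm at least one. As $v$ varies, they span the $L_{-1}$-descendants in $V_m$ of the quasi-primary vectors of weight $n$. For $1\leq n\leq m$ these subspaces are orthogonal and span $V_m$. Hence $\|\phi_m\|\leq C'\sqrt m\,(K_2\delta)^m$, which gives the stated bound.

Now let $u'$ and $v$ be arbitrary. By this bound and the energy bounds for $v$, the series (\ref{laurent}) converges for $|w-1|>K_0\delta$. At $w=0$ it becomes, by skew-symmetry,
$$
\langle u',F(1)v\rangle=\sum_m\langle u',Y(\phi_m,1)v\rangle .\qedhere
$$
\end{proof}

\begin{proposition}\label{rigid}
There is a grading preserving linear map $X:V\to V$ such that the derivative of the bilinear map $Y$ is
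$$
\dot Y(v,z)=Y(Xv,z)-[X,Y(v,z)]\qquad(v\in V).
$$
\end{proposition}
\begin{proof}
Choose $\delta$ with $K_0\delta<1/5$, and take $X_0$ from Proposition \ref{local}. Subtracting a scalar, we may assume $X_0\Omega=0$. By Lemma \ref{expansion}, applied to $\nu$,
$$
\partial_{X_0}L_{-1}=\sum_m(\phi_m)_{-1},\qquad\|\phi_m\|=O(5^{-m}).
$$
Put $\chi_m=\phi_m/(1-m)$ and $X_1=\sum_{m\geq2}(\chi_m)_0$. By (\ref{skew}) this sum converges on each energy level. Let $X=X_0+X_1$. We use $\partial_X$ only on individual modes, so $X$ need not be a smooth operator.

For $v\in V_m$ we have $[v_0,L_{-1}]=(m-1)v_{-1}$. Hence $\partial_XL_{-1}=(\phi_1)_{-1}$. But $L_{-1}\Omega=0$ for all $t$, and $X\Omega=0$. So $\phi_1=(\partial_XL_{-1})\Omega=0$, that is, $\partial_XL_{-1}=0$.

Let $a$ be a word; as a vector of $V$ it depends on $t$. We claim that the family $\partial_Xa_k$ is expandable. By Lemma \ref{expansion} it suffices to consider
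\begin{equation}\label{double}
[X_1,a_k]=\sum_{m\geq2}\sum_{j\geq0}\binom{m-1}{j}\big((\chi_m)_{(j)}a\big)_k .
\end{equation}
By skew-symmetry, $(\chi_m)_{(j)}a=\sum_l\pm\frac1{l!}L_{-1}^l\,a_{(j+l)}\chi_m$. In a unitary representation of ${\mathfrak{sl}}_2$, the map $L_{-1}^l/l!$ into level $n$ has norm at most $2^n$. Therefore $\|(\chi_m)_{(j)}a\|\leq C(1+m)^s2^m\|\chi_m\|$. The binomial coefficients add up to less than $2^m$. So by (\ref{skew}) the matrix elements of (\ref{double}) converge absolutely, and regrouping the terms by weight proves the claim.

For all $t$ we have $Y(a,z)\Omega=e^{zL_{-1}}a$. Differentiating, and using $\partial_XL_{-1}=0$ and $X\Omega=0$, we get
$$
(\partial_XY(a,z))\Omega=e^{zL_{-1}}(\dot a+Xa).
$$
Thus the expandable family $\partial_Xa_k-(\dot a+Xa)_k$ annihilates $\Omega$, and so it vanishes. On the other hand,
$$
\partial_XY(a,z)=\dot Y(a,z)+Y(\dot a,z)+[X,Y(a,z)].
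$$
Since the words span $V$, the proposition follows.
\end{proof}

We can now state the main result.

\begin{theorem}\label{main}
Up to isomorphism, there are only finitely many unitary holomorphic vertex operator algebras with a given central charge and a given character.
\end{theorem}
\begin{proof}
The case $c=0$ is trivial. Suppose first that $c$ is a positive multiple of $16$, and that $\X$ represents infinitely many isomorphism classes. Choose a minimal real algebraic set $\Z\subset\RR^D$ such that $\X\cap\Z$ still does so. Then $\Z$ is irreducible and $\X\cap\Z$ is Zariski dense in it. So the previous sections apply, and provide the open set $O$.

Shrinking $O$, choose monomials that form bases of the spaces $V^x_n$, $n\leq2N$, for all $x\in O$. Let $C(x)$ be the list of structure constants of the products $u_{(j)}v$ for which $u$, $v$ and $u_{(j)}v$ have weight at most $2N$. The group $G=\prod_{n\leq2N}{\rm GL}(d_n,\CC)$ acts on such lists by changes of basis.

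Every tangent vector of $O$ is the initial velocity of a real analytic periodic curve in $O$. So by Proposition \ref{rigid}, every directional derivative of $C$ at $x$ is tangent to the orbit $G\,C(x)$. Pass to a connected open subset $O'\subset O$ on which the dimension of this orbit is constant. Along any smooth path in $O'$ we can then write $\dot C=\xi(t)C$, with a smooth curve $\xi$ in the Lie algebra of $G$. Integrating, we see that $C(O')$ lies in a single orbit.

Fix $x_0\in O'$. For each $x\in O'$ we obtain a graded linear isomorphism $\varphi$ from $\oplus_{n\leq2N}V_n^x$ onto $\oplus_{n\leq2N}V_n^{x_0}$ which respects the products. It preserves $\Omega$, and it also preserves $\nu$. Indeed, $\omega=\varphi(\nu)-\nu$ satisfies $\omega_{(1)}\nu=0$ and $\omega_{(2)}V_1=0$. By skew-symmetry the first equation reads $2\omega=L_{-1}L_1\omega$, so $\omega=L_{-1}v$ with $v\in V_1$. The second then says that $(v,V_1)=0$, whence $v=0$.

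Hence, for every $x\in O'$, the space $V_1^{x_0}\oplus\ldots\oplus V_N^{x_0}$ has a homogeneous basis which starts with $\sqrt{2/c}\,\nu$ and satisfies (\ref{ope}) with the coefficients $x$. By Chevalley's theorem, the set of all $x\in\Z_\CC$ with this property is constructible. It contains the Zariski dense set $O'$, so it contains a nonempty Zariski open subset of $\Z_\CC$. By the remark after Lemma \ref{words}, $V^x\cong V^{x_0}$ for every $x\in\X$ in this subset. So a proper algebraic subset of $\Z$ already represents infinitely many classes. This contradicts the minimality of $\Z$.

Finally, let $c\equiv8$ modulo $16$, and let $V_{E_8}$ be the $E_8$ lattice VOA. By the case just proved, $V\otimes V_{E_8}$ belongs to finitely many isomorphism classes. Its weight one Lie algebra is reductive \cite{DM2}, and $V$ is the commutant of one of its finitely many simple ideals. So there are finitely many possibilities for $V$.
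\end{proof}

\begin{corollary}
Up to isomorphism, there are only countably many unitary holomorphic VOAs. There are only finitely many with $c\leq40$; in particular, finitely many with $c=24$ and $V_1=0$. For each $c$ and $d$, only finitely many of central charge $c$ satisfy $\dim V_n\leq d$ for all $n\leq c/24$. The same statements hold for the conformal nets that they generate.
\end{corollary}
\begin{proof}
The character is determined by $c$ and the integers $\dim V_n$, $n\leq c/24$. With the theorem, this gives the first and the third statement. For $c\leq40$ only $\dim V_1$ enters. It is bounded, since $V_1$ is a reductive Lie algebra of rank at most $c$ \cite{DM2}. Isomorphic unitary VOAs generate isomorphic nets \cite{CKLW}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDM} K. Barron, C. Dong and G. Mason: Twisted sectors for tensor product vertex operator algebras associated to permutation groups. {\it Commun. Math. Phys.} {\bf 227} (2002), 349--384.

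\bibitem{CM} S. Carnahan and M. Miyamoto: Regularity of fixed-point vertex operator subalgebras. arXiv:1603.05645.

\bibitem{CC} S. Carpi and G. Codogni: Vertex operator algebras, partition functions and Teichm\"uller modular forms. arXiv:2605.26972.

\bibitem{CKLW} S. Carpi, Y. Kawahigashi, R. Longo and M. Weiner: From vertex operator algebras to conformal nets and back. {\it Mem. Amer. Math. Soc.} {\bf 254} (2018), no. 1213.

\bibitem{CTW} S. Carpi, Y. Tanimoto and M. Weiner: Local energy bounds and strong locality in chiral CFT. {\it Commun. Math. Phys.} {\bf 390} (2022), 169--192.

\bibitem{DM1} C. Dong and G. Mason: Holomorphic vertex operator algebras of small central charge. {\it Pacific J. Math.} {\bf 213} (2004), 253--266.

\bibitem{DM2} C. Dong and G. Mason: Rational vertex operator algebras and the effective central charge. {\it Int. Math. Res. Not.} (2004), 2989--3008.

\bibitem{ELMS} J. van Ekeren, C. H. Lam, S. M\"oller and H. Shimakura: Schellekens' list and the very strange formula. {\it Adv. Math.} {\bf 380} (2021), 107567.

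\bibitem{EMS} J. van Ekeren, S. M\"oller and N. R. Scheithauer: Construction and classification of holomorphic vertex operator algebras. {\it J. Reine Angew. Math.} {\bf 759} (2020), 61--99.

\bibitem{FJ} K. Fredenhagen and M. J\"or\ss: Conformal Haag-Kastler nets, pointlike localized fields and the existence of operator product expansions. {\it Commun. Math. Phys.} {\bf 176} (1996), 541--554.

\bibitem{FLM} I. Frenkel, J. Lepowsky and A. Meurman: {\it Vertex Operator Algebras and the Monster.} Academic Press, 1988.

\bibitem{FrG} F. Gabbiani and J. Fr\"ohlich: Operator algebras and conformal field theory. {\it Commun. Math. Phys.} {\bf 155} (1993), 569--640.

\bibitem{GG} M. R. Gaberdiel and T. Gannon: Zhu's algebra, the $C_2$ algebra, and twisted modules. {\it Contemp. Math.} {\bf 497} (2009), 65--78.

\bibitem{HT1} A. G. Henriques and J. E. Tener: Every conformal net has an associated unitary VOA. arXiv:2507.20735.

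\bibitem{HT2} A. G. Henriques and J. E. Tener: Integrable VOAs. arXiv:2612.14770.

\bibitem{Hoehn} G. H\"ohn: Genera of vertex operator algebras and three-dimensional topological quantum field theories. {\it Fields Inst. Commun.} {\bf 39} (2003), 89--107.

\bibitem{KS} A. Kapustin and N. Sopenko: Local Noether theorem for quantum lattice systems and topological invariants of gapped states. {\it J. Math. Phys.} {\bf 63} (2022), 091903.

\bibitem{KaLi} M. Karel and H. Li: Certain generating subspaces for vertex operator algebras. {\it J. Algebra} {\bf 217} (1999), 393--421.

\bibitem{Kato} T. Kato: On the adiabatic theorem of quantum mechanics. {\it J. Phys. Soc. Japan} {\bf 5} (1950), 435--439.

\bibitem{KL} Y. Kawahigashi and R. Longo: Classification of local conformal nets. Case $c<1$. {\it Ann. of Math.} {\bf 160} (2004), 493--522.

\bibitem{King} O. D. King: A mass formula for unimodular lattices with no roots. {\it Math. Comp.} {\bf 72} (2003), 839--863.

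\bibitem{LQ} A. R. Linshaw and F. Qi: Deformation rigidity of some simple affine VOAs. Preprint.

\bibitem{LX} R. Longo and F. Xu: Topological sectors and a dichotomy in conformal field theory. {\it Commun. Math. Phys.} {\bf 251} (2004), 321--364.

\bibitem{McR} R. McRae: On rationality for $C_2$-cofinite vertex operator algebras. arXiv:2108.01898.

\bibitem{OAI} OpenAI: Strongly rational unitary vertex operator algebras and conformal nets. Preprint, September 2026, github.com/openai/math.

\bibitem{Sad} A. Sadullaev: An estimate for polynomials on analytic sets. {\it Math. USSR Izv.} {\bf 20} (1983), 493--502.

\bibitem{Sch} A. N. Schellekens: Meromorphic $c=24$ conformal field theories. {\it Commun. Math. Phys.} {\bf 153} (1993), 159--185.

\bibitem{weiner} M. Weiner: Local equivalence of representations of ${\rm Diff}^+(S^1)$ corresponding to different highest weights. {\it Commun. Math. Phys.} {\bf 352} (2017), 759--772.

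\bibitem{WM} N. Wiener and P. Masani: The prediction theory of multivariate stochastic processes, I. {\it Acta Math.} {\bf 98} (1957), 111--150.

\bibitem{Zhu} Y. Zhu: Modular invariance of characters of vertex operator algebras. {\it J. Amer. Math. Soc.} {\bf 9} (1996), 237--302.

\end{thebibliography}
\end{document}
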